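# Every finite-dimensional continuum is an ω-limit set of a scalar bistable heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that bounded solutions of $u_t=\Delta u+f(u)$ on a smooth bounded domain need not converge, even though $f\in C^\infty(\mathbb R)$ does not depend on $x$. This holds in every dimension $N\ge2$, under Dirichlet or Neumann conditions, and with $f$ bistable. In fact every finite-dimensional continuum occurs as an ω-limit set, which determines the possible ω-limit sets up to homeomorphism. For $N\ge3$ the domain can be the unit ball.

## 1. Introduction

Consider
$$u_t=\Delta u+f(u)\quad\text{in }\Omega\times(0,\infty) \tag{1}$$
on a bounded domain $\Omega\subset\mathbb R^N$, with homogeneous Dirichlet or Neumann conditions. For a bounded solution, let $\omega(u)$ be the set of uniform subsequential limits of $u(\cdot,t)$ as $t\to\infty$. It consists of equilibria and is a *continuum*: a nonempty compact connected metric space. The basic question is whether it must be a single point.

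**Known results.** Convergence holds in the following cases:

- $N=1$ (Zelenyak [17], Matano [8]);
- $f$ is analytic (Simon [14]);
- the linearizations at the limiting equilibria have kernels of dimension at most one (Hale–Raugel [3]);
- $u$ is a positive Dirichlet solution on a ball (Haraux–Poláčik [4]);
- the initial datum is generic (Lions [7], Poláčik [9]).

The known counterexamples use a nonlinearity $f(x,u)$ that depends on position. Poláčik and Rybakowski [12] obtained a circle as an ω-limit set on a disk, with $f$ of any finite smoothness. Poláčik and Simondon [13] obtained nonconvergence on arbitrary smooth bounded domains in dimension $N\ge 2$, with $f(x,u)$ of class $C^\infty$. To our knowledge, the problem for the spatially homogeneous equation (1) has remained open. See [10, 11] for background.

A related question is how much the kinetics $\dot u=f(u)$ constrain an order-preserving reaction–diffusion equation. Extending a construction of Smale [15], Enciso [2] found a cooperative system of three equations with a continuum of nonconstant steady states, although every kinetic solution tends to one of three equilibria.

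**The new result.** Call $f$ *bistable* if it has exactly three zeros $-u_+<0<u_+$, all simple, and $f'(0)>0$.

**Theorem 1.** *Let $N\ge2$, fix either boundary condition, and let $X$ be a finite-dimensional continuum. There are a bounded $C^\infty$ domain $\Omega\subset\mathbb R^N$, a bistable $f\in C^\infty(\mathbb R)$, and a bounded solution of (1) such that $\omega(u)$ is homeomorphic to $X$.*

*For $N\ge3$, $\Omega$ can be the unit ball. For $N=2$, it can be simply connected. The conclusion also holds, for every $X$, on a square with Dirichlet conditions and on a regular hexagon with Neumann conditions.*

No other spaces occur. Indeed, a difference $z$ of two elements of $\omega(u)$ satisfies $\|\nabla z\|_2^2\le C\|z\|_2^2$. Hence projection onto finitely many eigenfunctions embeds $\omega(u)$ in a Euclidean space.

The theorem also applies to the systems considered in [2], with any number of species. Take $f_i(u)=f(u_i)+\beta\sum_j(u_j-u_i)$ with $\beta>\sup f'$, which is finite for our $f$. This system is strongly cooperative, every kinetic solution tends to one of three equilibria, and the diagonal carries (1).

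We do not treat arbitrary domains, since the method needs a multiple eigenvalue. In particular, the disk is not covered.

**Idea of the proof.** As in [12, 13], we work on a centre manifold. We take $f(u)=\lambda u-g(u)$, where $\lambda$ is a multiple eigenvalue and $g$ is small. The dynamics then approximates the gradient flow of $\int_\Omega G(\varphi)$ on the eigenspace, where $G'=g$.

The difficulty is that $G$ has only one variable. We use it only in thin windows near the maximum and minimum of $\varphi$. There the energy detects the Hessian determinants of $\varphi$ at its peaks, and these provide directions in which to steer. A symmetric minimum supplies the energy for the motion. The $n$-th step uses windows of width about $1/(n\log^2n)$ and can move the solution a distance of about $1/(n\log n)$. The total width is finite, but the total distance is infinite.

## 2. Peak configurations

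Let $\Omega$ be smooth or one of the two polygons. Let $\Gamma\subset O(N)$ be a finite group preserving $\Omega$; for the polygons it is the full symmetry group. Fix $\lambda>0$, and let $V$ be the space of all $\Gamma$-invariant eigenfunctions of $-\Delta$ with eigenvalue $\lambda$.

Give $V$ the $L^2$ inner product, with norm $|\cdot|$ and gradient $\operatorname{grad}$. Define $K_x\in V$ by $\langle K_x,\varphi\rangle=\varphi(x)$. The orthogonal projection onto $V$ is $Pz=\int_\Omega z(x)K_x\,dx$.

Suppose that $\varphi_*\in V$ and interior points $x_0,\dots,x_k$ in distinct $\Gamma$-orbits, with $k\ge1$, satisfy:

**(A)** The minimum of $\varphi_*$ on $\overline\Omega$ is negative and attained exactly on $\Gamma x_0$. Its maximum is positive and attained exactly on $\Gamma x_1\cup\dots\cup\Gamma x_k$. All these critical points are nondegenerate.

For $\varphi$ near $\varphi_*$, they continue to critical points $x_j(\varphi)$. Below, $1\le i\le k$ and $0\le j\le k$. Put
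$$M_0=-\varphi(x_0(\varphi)),\qquad M_i=\varphi(x_i(\varphi)),\qquad a_j=\#(\Gamma x_j)\,\bigl|\det D^2\varphi(x_j(\varphi))\bigr|^{-1/2}.$$
Then $\min\varphi=-M_0$ and $\max\varphi=\max_iM_i$. Also $\operatorname{grad}M_0=-K_{x_0(\varphi)}$ and $\operatorname{grad}M_i=K_{x_i(\varphi)}$.

We call $\varphi_*$ a *$k$-configuration* if, in addition:

**(B)** Near $\varphi_*$, $a_0$ is a constant multiple of $M_0^{-N/2}$.

**(C)** The gradients of $M_0,\dots,M_k,a_1,\dots,a_k$ are linearly independent at $\varphi_*$.

**(D)** For some $c>0$ and all $i$, $\;|K_{x_0}(x_i)/c+1|<1/(100k)$.

**Theorem 2.** *If a $k$-configuration exists, then every continuum $X\subset\mathbb R^k$ is homeomorphic to $\omega(u)$ for a bounded solution of (1) with some bistable $f\in C^\infty(\mathbb R)$.*

We prove this in Sections 3–5. In Sections 6 and 7 we construct $k$-configurations for every $k$. Theorem 1 follows, because every finite-dimensional continuum embeds in some $\mathbb R^k$ by the Menger–Nöbeling theorem.

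We will obtain (C) from the following lemma.

**Lemma 3.** *Suppose that (A), (B), (D) hold, together with:*

**(C′)** *The evaluations at $x_0,\dots,x_k$ are independent on $V$. For each $i$, some $\psi_i\in V$ vanishes with its gradient at $x_0,\dots,x_k$, has $D^2\psi_i(x_i)\ne0$, and has zero Hessian at the other points among $x_1,\dots,x_k$.*

*Then a $k$-configuration exists.*

*Proof.* For small $t$, the function $\varphi_*+\sum t_i\psi_i$ has the same points $x_j$ and the same values $M_j$. So (A), (B), (D) persist. Along this family $a_i$ depends only on $t_i$.

The polynomial $\det(D^2\varphi_*(x_i)+t_iD^2\psi_i(x_i))$ is nonconstant, since the first matrix is definite and the second is symmetric and nonzero. Thus $\partial a_i/\partial t_i\neq0$ for small $t_i\ne0$, which gives (C). ∎

## 3. One step in the eigenspace

Fix a $k$-configuration. Set
$$\kappa=|K_{x_0}|^2/c,\qquad w(\varphi)=\kappa\,\frac{\operatorname{grad}M_0}{|\operatorname{grad}M_0|^2}.$$
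By (D), near $\varphi_*$ we have
$$dM_0(w)=\kappa,\qquad |dM_i(w)-1|<1/(100k). \tag{2}$$
Let $W(\varphi)$ be the span of the $2k+1$ gradients in (C). Then $\mathcal D=W\cap\bigcap_j\ker dM_j$ is a smooth distribution of rank $k$. Fix a small closed ball $\mathcal U$ about $\varphi_*$ such that all these local statements hold on the ball of twice the radius.

Put
$$\tau_n=\frac1{n\log^2n},\qquad R_n=\log n.$$
Say that $p\in V$ is *$(b,\tau)$-aligned* if $|M_i(p)-b+i\tau|<\tau/20$ for all $i$. In this section, constants and the symbols $O$, $o$ (as $n\to\infty$) depend only on the configuration.

**Lemma 4.** *Let $n$ be large, and write $\tau=\tau_n$, $R=R_n$. Let $p\in\mathcal U$ be $(b,\tau)$-aligned, and let $\xi\in\mathcal D(p)$ with $|\xi|\le R$. There is $h\in C_c^\infty(\mathbb R)$, supported in a fixed bounded interval, such that the solution of*
$$\dot\psi=-Ph(\psi),\qquad\psi(0)=p,$$
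*converges to a point $p'$, and:*

(a) *$M_0(p')=M_0(p)-\kappa(k+4)\tau$, and $p'$ is $(b',\tau_{n+1})$-aligned, where $b'=b-(k+\frac{16}5)\tau$.*

(b) *$|p'-p-\tau\xi|\le C\tau$, and $|\psi(t)-p|\le C\tau R$ for all $t\ge0$.*

(c) *$\frac d{dt}M_j(\psi(t))<0$ for all $t\ge0$ and all $j$.*

(d) *$h=0$ on $[\min p',\,b-(k+1)\tau]$, and $h<0$ immediately to the left of this interval.*

Note that (a) gives $\max p'<b-(k+1)\tau$.

*Proof.* **The energy of thin windows.** For smooth functions vanishing on a left half-line, define
$$\mathcal AG(y)=\int_{\mathbb R^N}G(y-|z|^2/2)\,dz.$$
This is $(2\pi)^{N/2}$ times the Riemann–Liouville integral of order $N/2$. It is therefore invertible, with $\mathcal A^{-1}H=(2\pi)^{-N}\mathcal A(H^{(N)})$. Both $\mathcal A$ and its inverse preserve vanishing on any given left half-line.

We will choose $H_0$ vanishing for $y\le-\kappa(k+4)$ and $H_+$ vanishing for $y\le-k-1$. Set $G_0=\mathcal A^{-1}H_0$, $G_+=\mathcal A^{-1}H_+$, and
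$$G(u)=\tau^{-N/2}\left[G_0\Bigl(\frac{-u-M_0(p)}\tau\Bigr)+G_+\Bigl(\frac{u-b}\tau\Bigr)\right].$$
Let $h=G'$ on $[-M_0(p)-\tau,\,b+\tau]$, cut off smoothly outside. Write
$$E(\varphi)=\int_\Omega G(\varphi),\qquad y_0=\frac{M_0(\varphi)-M_0(p)}\tau,\qquad y_i=\frac{M_i(\varphi)-b}\tau,$$
and let $H_i=H_+$, $G_i=G_+$. When all $y_j<1$, we have $\operatorname{grad}E=Ph(\varphi)$, and the Morse lemma with parameters gives
$$E=\sum_j\int G_j(y_j-|z|^2/2)\,J_j(\sqrt\tau z,\varphi)\,dz.$$
Here $J_j$ is smooth, $J_j(0,\varphi)=a_j(\varphi)$, and $z$ ranges over a fixed bounded set.

The mean of $J_j(\cdot,\varphi)$ over the sphere of radius $r$ is $a_j+\gamma_jr^2+O(r^4)$, with $\gamma_j$ smooth. This expansion can be differentiated in $\varphi$. Integration by parts gives $\int G_j'(y-|z|^2/2)|z|^2dz=NH_j(y)$. Therefore
$$\operatorname{grad}E=\sum_j\Bigl[\tau^{-1}a_jH_j'(y_j)\operatorname{grad}M_j+H_j(y_j)Z_j\Bigr]+O\Bigl(\tau\max_j\|H_j\|_{C^{N+1}(-\infty,1]}\Bigr), \tag{3}$$
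where $Z_j=\operatorname{grad}a_j+N\gamma_j\operatorname{grad}M_j$. By (B), $Z_0$ is parallel to $\operatorname{grad}M_0$.

**Choice of the windows.** Let $v=\xi+v_0$, where $v_0$ is the vector in the span of the $\operatorname{grad}M_j(p)$ determined by
$$dM_0(v)=-\kappa,\qquad dM_i(v)=\frac{b'-i\tau_{n+1}-M_i(p)}\tau+(k+3)\,dM_i(w), \tag{4}$$
all evaluated at $p$. Alignment, (2), and $\tau_{n+1}/\tau_n\to1$ give
$$\bigl|dM_i(v)+\tfrac15\bigr|\le\tfrac1{20}+\tfrac{k+3}{100k}+o(1)\le\tfrac1{10}. \tag{5}$$
In particular $|v_0|\le C$.

We use $s=-y_0/\kappa$ as a clock, and also write $s=-y/\kappa$ for the argument $y$ of $H_0$. Fix smooth functions as follows:

- $G_*=0$ for $y\le-\kappa(k+4)$, and $G_*'>0$ elsewhere;
- $\zeta$ is nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$;
- $\chi$ is supported in $(-\frac58,\frac38)$ and equals $1$ on $[-\frac12,\frac14]$;
- $\chi_0(y)=1$ for $s\le2$, and $\chi_0(y)=0$ for $s\ge3$.

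Define $S$ by $S(-\infty)=0$ and $S'(y)=\zeta(R(s-1))\,(\mathcal AG_*)'(y)$. Then $S$ is constant for $s\le1$ and equals $\mathcal AG_*$ for $s\ge1+1/R$. Since $\zeta$ is monotone,
$$|S(y)-S(0)|\le CS'(y)\qquad(s\le1+1/R). \tag{6}$$
Set
$$H_0(y)=R^2S(y)+\tau\beta_0\,y\,\chi_0(y),\qquad H_+(y)=\sum_i(\alpha_i+\tau\beta_iy)\,\chi(y+i),$$
where the coefficients are determined by the following identity at $p$:
$$-v=R^2S(0)Z_0+\sum_i\alpha_iZ_i+\sum_j\beta_ja_j\operatorname{grad}M_j. \tag{7}$$
By (C) this has a unique solution. Since $Z_0$ is parallel to $\operatorname{grad}M_0$, we get $\alpha_i,\beta_i=O(R)$ and $\beta_0=O(R^2)$. The error in (3) is thus $O(\tau R^C)$, which tends to zero faster than any power of $1/R$.

**The trajectory.** We estimate under the assumption $|\psi-p|\le\tau R^2$. The estimates give $|\psi-p|\le C\tau R$, so the assumption never fails.

*Range $0\le s\le1+1/R$.* As long as every $y_i+i$ lies in $[-\frac12,\frac14]$, (3), (6) and (7) give
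$$\dot\psi=v-\mu\,w(\psi)+O(\tau R^C),$$
where $\mu\ge0$, and $\mu=0$ for $s\le1$. Hence $\tau\dot s=1+\mu+O(\tau R^C)>0$, and
$$\frac1\tau\frac{d\psi}{ds}=\frac{v-\mu\,w(p)}{1+\mu}+O(\tau R^C).$$
By (2) and (5), each $dy_i/ds$ is negative and bounded.

On $[0,1]$, $\psi$ changes by $\tau v+o(\tau)$, and $y_i$ changes by $dM_i(v)+o(1)$. On $[1,1+1/R]$, $\psi$ changes by $O(\tau)$, and $y_i$ changes by $O(1/R)$. So $y_i+i$ stays in $[-\frac7{20}-o(1),\frac1{20}]$, as required.

*Range $1+1/R\le s\le k+3$.* Here $S'$ is bounded below by a positive constant, and (3) gives
$$\operatorname{grad}E=\tau^{-1}\bigl(R^2a_0S'\operatorname{grad}M_0+O(R)\bigr).$$
Hence $\dot s>0$ and
$$\frac1\tau\frac{d\psi}{ds}=-w(p)+o(1). \tag{8}$$
By (2), all $y_i$ decrease, and they are below $-k-1$ when $s=k+3$.

*Range $k+3\le s<k+4$.* The upper window no longer contributes, and $G_0=R^2G_*$ on the relevant half-line. Thus $h(\psi)$ is nonpositive, not identically zero, and supported within $O(\sqrt\tau)$ of $\Gamma x_0(\psi)$. Consequently $\dot\psi=\int|h(\psi)|K_x\,dx$ is a positive multiple of $-\operatorname{grad}M_0+O(\sqrt\tau)$. Again $\dot s>0$ and (8) holds.

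The vector field vanishes when $s=k+4$. So $s\uparrow k+4$ as $t\to\infty$, and $\psi$ converges to a point $p'$.

The total change in $y_i$ is $dM_i(v)-(k+3)dM_i(w)+o(1)$. By (4), $M_i(p')=b'-i\tau_{n+1}+o(\tau)$. This proves (a). Statements (b) and (c) follow from the estimates in the three ranges, and (d) follows from the definition of $h$. ∎

## 4. Performing a step in the PDE

Let $\mathcal X$ be the space of $\Gamma$-invariant continuous functions on $\overline\Omega$, vanishing on $\partial\Omega$ in the Dirichlet case, with the supremum norm $\|\cdot\|$. The heat semigroup on $\mathcal X$ is strongly continuous and compact. For the polygons, this follows by reflection to a torus, as in Section 7.

For a small $\varepsilon_*\in(0,\lambda)$, let
$$\mathcal G=\{g\in C_c^\infty(\mathbb R):\ g(0)=0,\ \|g'\|_\infty<\varepsilon_*\}.$$

**Lemma 5.** *For each $g\in\mathcal G$ there is a Lipschitz map $\sigma_g:V\to\mathcal X$ such that*
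$$\|\sigma_g(\varphi)\|\le C\|g(\varphi)\|,\qquad\|\sigma_g(\varphi)-\sigma_{\tilde g}(\varphi)\|\le C\|g-\tilde g\|_\infty .$$
*Moreover, $g(\varphi+\sigma_g(\varphi))\equiv0$ if and only if $g(\varphi)\equiv0$. Every solution of*
$$\dot\varphi=F_g(\varphi):=-Pg(\varphi+\sigma_g(\varphi))$$
*gives a solution $u=\varphi+\sigma_g(\varphi)$ of $u_t=\Delta u+\lambda u-g(u)$.*

*Proof.* This is the Lyapunov–Perron construction. Choose $\gamma>0$ smaller than the distance from $\lambda$ to the rest of the spectrum. Let $\mathcal Y$ be the space of continuous $z:\mathbb R\to\mathcal X$ with finite norm $\sup_te^{-\gamma|t|}\|z(t)\|$.

For $y\in\mathcal Y$, the problem $z_t=(\Delta+\lambda)z+y$, $Pz(0)=0$, has a unique mild solution $z=\mathcal Ky\in\mathcal Y$. It is obtained by integrating the stable, unstable and central parts from $-\infty$, $+\infty$ and $0$, respectively. The operator $\mathcal K$ is bounded.

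Take $\varepsilon_*\|\mathcal K\|\le\frac14$. Then $z\mapsto-\mathcal Kg(\varphi+z)$ is a contraction. Define $\sigma_g(\varphi)=z(0)$, where $z$ is its fixed point. Lipschitz continuity and both estimates follow, with $C=\frac43\|\mathcal K\|$. Also
$$\|g(\varphi+\sigma_g(\varphi))-g(\varphi)\|\le\tfrac13\|g(\varphi)\|,$$
which proves the equivalence.

Finally, $u=\varphi+z$ is the only solution of the PDE in $\mathcal Y$ with $Pu(0)=\varphi$. Applying this to its time translates gives $u(t)=Pu(t)+\sigma_g(Pu(t))$. So $Pu(t)$ is the trajectory of $F_g$ through $\varphi$. ∎

Say that $g$ *stops at* $p$ if, for some $r>0$,
$$g=0\ \text{ on }[\min p,\ \max p+r],\qquad g\le0\ \text{ on }[\min p-r,\ \min p].$$

**Lemma 6.** *Let $p,h,\psi,p'$ be as in Lemma 4. Suppose that $g\in\mathcal G$ stops at $p$, and that a trajectory $\varphi(t)$ of $F_g$ converges to $p$. Let $\varphi_\varepsilon$ be the trajectory of $F_{g+\varepsilon h}$ with the same initial value.*

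*For every $\eta>0$ there is $T$ such that, for all sufficiently small $\varepsilon>0$:*

- *$\varphi_\varepsilon(t)$ lies within $\eta$ of $\psi([0,\infty))$ for $t\ge T$;*
- *$\varphi_\varepsilon$ converges to a point $p_\varepsilon$ with $|p_\varepsilon-p'|<\eta$ and $M_0(p_\varepsilon)=M_0(p')$;*
- *$g+\varepsilon h$ stops at $p_\varepsilon$.*

*Proof.* Write $F=F_{g+\varepsilon h}$, and for $\phi\in V$ write $u=\phi+\sigma_{g+\varepsilon h}(\phi)$. Constants may now depend on $g$ and $h$, but not on $\varepsilon$.

We claim that there are fixed closed balls $B$ about $p$ and $B'$ about $p'$ on which, for small $\varepsilon$,
$$|F|\le-C_1\,dM_0(F). \tag{9}$$
The vectors satisfying such an inequality form a convex cone, so contributions to $F$ can be treated separately.

Near $p$, Lemma 5 gives $\|u-p\|\le C(|\phi-p|+\varepsilon)$. Hence $g(u)$ is nonpositive and supported near $\Gamma x_0(p)$. So $-Pg(u)$ is a nonnegative superposition of vectors close to $-\operatorname{grad}M_0(p)$. Also $-Ph(u)$ is close to $\dot\psi(0)$, and $dM_0(\dot\psi(0))<0$. This proves (9) on $B$, and shows that $F\neq0$ there.

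By Lemma 4(c), the range of $p'$ lies in the interior of the range of $p$. By Lemma 4(d), there is therefore $r'>0$, independent of $\varepsilon$, such that $g+\varepsilon h$ vanishes on $[\min p',\max p'+r']$ and is negative on $[\min p'-r',\min p')$. The superposition argument now proves (9) on $B'$. With the equivalence in Lemma 5, it also gives
$$F(\phi)=0\iff M_0(\phi)\le M_0(p')\qquad(\phi\in B'). \tag{10}$$

Choose $T_1$ with $\psi(T_1)$ very close to $p'$. Fix a compact neighbourhood $\mathcal T$ of $\psi([0,T_1])$ on which $dM_0(-Ph(\phi))<0$ and $\max\phi\le\max p+r/2$. Then choose a small $\delta>0$, and choose $T$ with
$$|\varphi(T)-p|<\delta,\qquad|M_0(\varphi(T))-M_0(p)|<\delta.$$
By continuous dependence, $\varphi_\varepsilon(T)$ satisfies the same inequalities for small $\varepsilon$. By (9), and since $F\ne0$ on $B$, the trajectory then reaches the level $M_0=M_0(p)-\delta$ at some time $T_\varepsilon$, along a path of length at most $2C_1\delta$.

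For $\phi\in\mathcal T$ with $M_0(\phi)\le M_0(p)-\delta$, the function $g$ vanishes on a fixed neighbourhood of the range of $\phi$. Hence $u=\phi+O(\varepsilon)$ and
$$F(\phi)=-\varepsilon Ph(\phi)+O(\varepsilon^2).$$
So $M_0$ keeps decreasing, and Gronwall's inequality gives
$$|\varphi_\varepsilon(T_\varepsilon+t/\varepsilon)-\psi(t)|\le C(T_1)(\delta+\varepsilon)\qquad(0\le t\le T_1).$$

The trajectory thus arrives as close to $p'$ as we wish, with $M_0>M_0(p')$. By (10) and uniqueness, this inequality persists. By (9), the remaining length of the trajectory is at most $C_1(M_0-M_0(p'))$. So it stays near $p'$ and converges to a zero $p_\varepsilon$ of $F$. By (10), $M_0(p_\varepsilon)=M_0(p')$, and hence $g+\varepsilon h$ stops at $p_\varepsilon$. ∎

## 5. Proof of Theorem 2

**Coordinates.** Let $\Sigma$ be the local submanifold on which $M=(M_0,\dots,M_k)$ equals $M(\varphi_*)$. Every point of $\Sigma$ near $\varphi_*$ is a $k$-configuration. Choose a smooth frame $Y_1,\dots,Y_k$ of $\mathcal D$ with $|Y_l|\le1$. These fields are tangent to $\Sigma$.

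Move $\varphi_*$ within $\Sigma$ to a point where the span of the $Y_l$ and their iterated brackets has locally maximal dimension $d\ge k$. We fix the constants of Section 3 after this move.

The dimension $d$ is locally constant on $\Sigma$. By Frobenius' theorem, $\Sigma$ has coordinates $z=(q,\tilde q)$ centred at $\varphi_*$, with $q\in\mathbb R^d$, such that the $Y_l$ are tangent to the leaves $\tilde q=\text{const}$ and are bracket generating on each leaf. Extend these to coordinates $(M,q,\tilde q)$ on $V$ near $\varphi_*$.

Choose $\rho>0$ so that the box $|M-M(\varphi_*)|,|q|,|\tilde q|\le3\rho$ lies in $\mathcal U$. After translating and scaling, we may assume $0\in X\subset\{q\in\mathbb R^d:|q|\le\rho\}$.

**The iteration.** Put
$$m_n=M_0(\varphi_*)+\kappa(k+4)\sum_{l\ge n}\tau_l,\qquad b_n=\max\varphi_*+\bigl(k+\tfrac{16}5\bigr)\sum_{l\ge n}\tau_l .$$
For a large $n_0$, let $p_{n_0}$ have coordinates $M_0=m_{n_0}$, $M_i=b_{n_0}-i\tau_{n_0}$, $z=0$. Let $g_{n_0}=0$. We construct $g_n\in\mathcal G$ and $p_n\in\mathcal U$ such that:

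- $p_n$ is $(b_n,\tau_n)$-aligned, and $M_0(p_n)=m_n$;
- $g_n$ stops at $p_n$;
- the trajectory $\varphi_n$ of $F_{g_n}$ starting at $p_{n_0}$ converges to $p_n$.

At step $n$ we select $Y\in\{0,\pm Y_1,\dots,\pm Y_k\}$ by a rule given below, which will keep $p_n$ in the box. Apply Lemma 4 with $\xi=R_nY(p_n)$ to obtain $h_n$. Then apply Lemma 6, with $\eta\le\tau_n$ small enough to preserve alignment, to obtain $T$. Choose $t_n\ge\max(T,t_{n-1}+1)$, starting from $t_{n_0-1}=0$.

Set $g_{n+1}=g_n+\varepsilon_nh_n$, with $\varepsilon_n>0$ so small that Lemma 6 applies and
$$\|\varepsilon_nh_n\|_{C^n}<2^{-n}\varepsilon_*,\qquad\sup_{[0,t_n]}|\varphi_{n+1}-\varphi_n|<2^{-n}. \tag{11}$$
Let $p_{n+1}$ be the limit of $\varphi_{n+1}$. The three properties persist, and
$$|\varphi_{n+1}(t)-p_n|\le C\tau_nR_n\qquad(t\ge t_n). \tag{12}$$

We have $p_{n+1}=p_n+\tau_nR_nY(p_n)+O(\tau_n)$. Also $(\tau_nR_n)^2\le\tau_n$ and $R_n|M(p_n)-M(\varphi_*)|=O(1)$. So the coordinates $z_n=(q_n,\tilde q_n)$ of $p_n$ satisfy
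$$z_{n+1}=z_n+\frac1{n\log n}\,Y|_\Sigma(z_n)+O(\tau_n), \tag{13}$$
with a uniform constant. Since $\sum\tau_n<\infty$, the sequence $\tilde q_n$ converges to some $\tilde q_\infty$, and $|\tilde q_n|\le\rho$ if $n_0$ is large.

**The steering rule.** We claim that for each $\delta\in(0,\rho/3)$ there is $n(\delta)$ with the following property. Suppose that
$$n\ge n(\delta),\quad x,x'\in X,\quad|x-x'|\le\delta,\quad|q_n-x|\le\delta,\quad|\tilde q_n|\le\rho.$$
Then a finite nonempty sequence of selections of $Y$ leads to $|q-x'|<\delta$ while keeping $|q-x|<3\delta$, whatever the errors in (13).

To see this, fix the starting point and $x,x'$. By the Chow–Rashevskii theorem, any two points of a connected open subset of a leaf can be joined inside that subset by finitely many arcs of the fields $\pm Y_l$. Apply this in $\{|q-x|<2\delta\}$ to reach $q=x'$.

Recurrence (13) is an Euler scheme. Its step sizes tend to zero and have infinite sum, and its additional errors are summable. For large $n$ it can therefore follow the broken trajectory as closely as desired, also from nearby starting points. Compactness of the set of starting points and pairs $x,x'$ gives a uniform $n(\delta)$.

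Now take $\delta_l\downarrow0$ with $\delta_1<\rho/3$, and take $n_0\ge n(\delta_1)$. Since $X$ is a continuum, it contains a finite chain from $0$ back to $0$ that is $\delta_l$-dense and has consecutive distances at most $\delta_l$. Follow this chain using the claim. Repeat it until $n\ge n(\delta_{l+1})$, and then pass to the next chain.

The points $p_n$ stay in the box, and the accumulation set of $(z_n)$ is exactly $X\times\{\tilde q_\infty\}$. Since $M(p_n)\to M(\varphi_*)$, the accumulation set of $(p_n)$ is a homeomorphic copy $\widehat X\subset\Sigma$ of $X$.

**The limit.** By (11), $g=\sum\varepsilon_nh_n$ is smooth and belongs to $\mathcal G$. The $\varphi_n$ converge locally uniformly to a trajectory $\varphi$ of $F_g$. By (11) and (12),
$$|\varphi(t)-p_n|\le C\tau_nR_n+2^{-n}\qquad(t_n\le t\le t_{n+1}).$$
So $\varphi$ is bounded and has ω-limit set $\widehat X$.

Every $h_n$ vanishes on $[\min\varphi_*,\max\varphi_*]$, which is the range of each element of $\widehat X$. Hence $\sigma_g=0$ on $\widehat X$. The bounded solution $u=\varphi+\sigma_g(\varphi)$ therefore has $\omega(u)=\widehat X$.

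Finally, choose $A$ so that $[-A,A]$ contains the range of $u$ and the support of $g$. Let $\vartheta$ be smooth and even, with $\vartheta=0$ on $[-A,A]$, $\vartheta'>0$ on $(A,\infty)$, and $\vartheta(s)=s^2$ for large $s$. Then
$$f(s)=\lambda s-g(s)-s\,\vartheta(s)$$
is bistable, because $g(0)=0$ and $|g'|<\lambda$. The function $u$ solves (1) with this $f$. ∎

## 6. Configurations in the ball, $N\ge3$

Let $\Gamma'$ be the group of signed permutations of the first $N-1$ coordinates. Let $\Gamma$ be generated by $\Gamma'$ and the reflection in the last coordinate. Take a large $\ell\equiv2\pmod4$, and let $\lambda$ be an eigenvalue of angular degree $\ell$ other than the lowest.

For either boundary condition, eigenvalues of the ball with different angular degrees are distinct. This consequence of Siegel's theorem is stated in [5, Propositions 2.2 and 2.3]. So $V$ consists of the functions $\varrho(r)Y(\theta)$, where $\varrho$ is fixed and $Y$ is a $\Gamma$-invariant spherical harmonic of degree $\ell$.

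**The radial factor.** We have
$$(r^{N-1}\varrho')'=-q\,r^{N-1}\varrho,\qquad q(r)=\lambda-\ell(\ell+N-2)/r^2,$$
and $q$ is increasing. Let $r_*<1$ be the first positive critical point of $\varrho$, and normalize $\varrho(r_*)=1$. Integrating over $(0,r_*)$ shows that $q(r_*)>0$, so $\varrho''(r_*)<0$. Beyond $r_*$, the function $\varrho^2+\varrho'^2/q$ strictly decreases. Hence $|\varrho|<1$ except at $r_*$.

**Condition (A).** Let $Q_\ell$ be the Gegenbauer polynomial for $S^{N-1}$, normalized by $Q_\ell(1)=1$. We use the classical estimates [16, §§7.32, 8.1]
$$|Q_\ell(\cos t)|\le C(\ell\sin t)^{1-N/2},\qquad Q_\ell(\cos(|z|/\ell))\to J(z)\ \text{ locally uniformly}.$$
Here $J(z)$, for $z\in\mathbb R^{N-1}$, is the mean of $\cos(z\cdot\theta)$ over $\theta\in S^{N-2}$.

Choose $r_0$ so that $J>0$ and $D^2J<0$ on $|z|\le r_0$. Then $\beta=\sup_{|z|\ge r_0}|J|<1$. Choose $\eta>0$ with $(1+\eta)\beta<1-\eta$.

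Let $\theta_0=e_N$. Fix points $\theta_1,\dots,\theta_k$ on the equator, lying in distinct $\Gamma'$-orbits and having trivial stabilizers in $\Gamma'$. Put
$$Y_j(\theta)=\tfrac12\sum_{\theta'\in\Gamma\theta_j}Q_\ell(\theta\cdot\theta'),\qquad Y=-t_0Y_0+\sum_it_iY_i,\qquad t\in[1-\eta,1+\eta]^{k+1}.$$
After magnification by $\ell$ about $\theta_j$, the function $Y$ converges to $\pm t_jJ$, uniformly in $t$. By elliptic estimates the convergence holds in $C^2_{\rm loc}$.

So for large $\ell$, each cap of radius $r_0/\ell$ about a point of $\Gamma\theta_j$ contains exactly one critical point of $Y$. It is a nondegenerate extremum of absolute value $t_j+o(1)$. Outside these caps, $|Y|\le(1+\eta)\beta+o(1)$. By Brouwer's theorem, we can choose $t$ so that all the extremal values have absolute value $1$.

Then $\varphi_*=\varrho Y$ satisfies (A). By symmetry and uniqueness in the caps, $x_0=r_*e_N$, and the $x_i$ lie on the equator of the sphere $r=r_*$.

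**Conditions (B) and (D).** For every $\varphi\in V$, the point $x_0$ is critical. By symmetry, its Hessian is block diagonal and scalar on $e_N^\perp$. Its last entry is $\varrho''(r_*)\varphi(x_0)$, and its trace is $-\lambda\varphi(x_0)$. So it is a fixed matrix times $\varphi(x_0)$, which gives (B).

The kernel $K_{x_0}$ is a positive multiple of $\varrho(r)Q_\ell(\theta\cdot e_N)$. Since $Q_\ell(0)<0$, the numbers $K_{x_0}(x_i)$ are equal and negative. This gives (D).

**Condition (C′).** Every homogeneous polynomial in the first $N-1$ variables has a unique harmonic polynomial extension that is even in the last variable. Since $\Gamma'$-invariant polynomials are even, every such polynomial of degree at most $\ell$ on the equator is the restriction of an admissible $Y$.

By Hermite interpolation and symmetrization, we can therefore prescribe the 2-jets of $Y$ along the equator at the points $x_i/r_*$. The degree needed depends only on $k$ and $N$.

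The mean of $Y$ over the equator is $Q_\ell(0)Y(e_N)$. So we can prescribe $Y(e_N)$ as well, by adding on the equator a multiple of $\prod_{\theta'}|\theta-\theta'|^4$, where $\theta'$ runs over $\bigcup_i\Gamma x_i/r_*$.

At $x_i$, the first derivatives of $\varrho Y$ in the radial and $e_N$ directions vanish automatically. If the equatorial 2-jet of $Y$ vanishes, then so does the full 2-jet of $\varrho Y$, by evenness and the eigenvalue equation. This proves (C′), and Lemma 3 gives a $k$-configuration.

## 7. Configurations in the plane

### 7.1 The square and the hexagon

Identify $\mathbb R^2$ with $\mathbb C$. We treat the two cases together.

| Condition | Ring $\mathcal O$ | $\varpi$ | $x_*$ | Polygon $\Pi$ |
|---|---|---|---|---|
| Dirichlet | $\mathbb Z[\mathrm i]$ | $1+\mathrm i$ | $\pi(1+\mathrm i)$ | square with vertices $\pm\pi,\pm\mathrm i\pi$ |
| Neumann | $\mathbb Z[e^{\mathrm i\pi/3}]$ | $\mathrm i\sqrt3$ | $4\pi/3$ | regular hexagon with centre $0$ and vertex $x_*$ |

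Let $U$ be the group of units of $\mathcal O$, and let $\Gamma$ be generated by $U$ and conjugation. For $\nu\in\mathcal O$ put $\chi_\nu(x)=\exp(\mathrm i\operatorname{Re}(\nu x))$. These are the characters of the torus
$$\mathbb T=\mathbb C/\{x:\chi_\nu(x)=1\text{ for all }\nu\in\mathcal O\}.$$
Write $\mathbb T[a]$ for the kernel of multiplication by $a\in\mathcal O$ on $\mathbb T$. Its characters are indexed by $\mathcal O/a$. We have $\mathbb T[\varpi]=\{0,\pm x_*\}$, where $x_*=-x_*$ in the square case.

Let $\lambda$ be a positive integer prime to $6$, and put $\Lambda=\{\nu\in\mathcal O:|\nu|^2=\lambda\}$. Every combination $\psi$ of the $\chi_\nu$ with $\nu\in\Lambda$ satisfies
$$\sum_{y\in\mathbb T[\varpi]}\psi(x+y)=0. \tag{14}$$
Reflection in the sides of $\Pi$, odd for the square and even for the hexagon, identifies $V$ with the real $\Gamma$-invariant combinations. For the square, (14) supplies the required oddness.

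The hexagon is a fundamental domain for $\mathbb T$. In the square case, $\Pi$ and $\Pi+x_*$ tile $\mathbb T$. In both cases $K_0$ is a positive multiple of $\Phi_\lambda=\sum_{|\nu|^2=\lambda}\chi_\nu$.

**Choice of $\lambda$.** Put $n_1=n_2=n=2000k$, and $n_l=1$ for $l\ge3$. We choose split primes $\alpha_1,\dots,\alpha_J$ of $\mathcal O$ with
$$|\alpha_l|>8\prod_{m<l}|\alpha_m|^{n_m}.$$
First choose $\alpha_1,\alpha_2$ large, and let $L=|\alpha_1\alpha_2|^2$. Then choose $\alpha_3,\dots,\alpha_J$ with five in each invertible residue class modulo $L$. This is possible by Dirichlet's theorem for $\mathcal O$, which says that each such class contains infinitely many split primes.

Let $\lambda=\prod|\alpha_l|^{2n_l}$. The elements of $\Lambda$ are the unit multiples of the *monomials* $\prod\alpha_l^{s_l}\bar\alpha_l^{\,n_l-s_l}$, with $0\le s_l\le n_l$. We need three facts.

**(L1)** *All but a fraction at most $4/(n+1)$ of $\Lambda$ is divisible by $L$.*

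Divisibility fails only if $s_1$ or $s_2$ belongs to $\{0,n\}$.

**(L2)** *The monomials satisfy no nontrivial linear relation with coefficients in $\mathcal O$ whose moduli sum to at most $8$.*

Group such a relation by powers of the last prime $\alpha_J$. The first nonzero grouped coefficient would be divisible by $\alpha_J$ but smaller than it in modulus. So all grouped coefficients vanish, and we conclude by induction.

**(L3)** *Let $a=\alpha_1\alpha_2$ or $a=\alpha_1\bar\alpha_2$. Each class modulo $\varpi a$ that is nonzero modulo $\varpi$ contains five elements of $\Lambda$ divisible by $\bar a$.*

For each prime factor $\alpha$ of $a$, use the factor $\alpha\bar\alpha^{n-1}$ if the class is zero modulo $\alpha$, and $\bar\alpha^n$ otherwise. Multiply these two factors by $\pm(\alpha_l/\bar\alpha_l)\prod_{m\ge3}\bar\alpha_m$, where $l\ge3$.

Since $\alpha_l/\bar\alpha_l\equiv1\pmod\varpi$, the sign fixes the class modulo $\varpi$. If $\alpha_l\equiv1\pmod{\bar a}$, then $\alpha_l/\bar\alpha_l\equiv\alpha_l\pmod a$. This can be any invertible class, for five values of $l$.

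**A function with many equal extrema.** The function $e=\sum_{\nu\in U}\chi_\nu$ has its maximum on $\mathbb T$ only at $0$ and its minimum only at $\pm x_*$, and these are nondegenerate. For the square this is immediate. For the hexagon it follows from $e=|1+\chi_1+\chi_{e^{\mathrm i\pi/3}}|^2-3$.

The same is true of $\Phi_{\lambda/L^2}$. Indeed, it is a sum of functions $e(\nu x)$, where each $\nu$ preserves $\{\pm x_*\}$ and two of the $\nu$ are coprime. Thus
$$\varphi_0(x)=-\Phi_{\lambda/L^2}(Lx)\in V$$
has minimum set $\mathbb T[L]$ and maximum set $\pm x_*+\mathbb T[L]$, all nondegenerate.

Write
$$\mathbb T[L]=A\oplus\bar A,\qquad A=\mathbb T[\alpha_1]\oplus\mathbb T[\alpha_2].$$
The group $U$ acts freely on $A\setminus\{0\}$. Choose $y_1,\dots,y_k\in A$ in distinct $U$-orbits, each with both components nonzero, such that $x_i=x_*+y_i$ lies in the interior of $\Pi$. This is possible because $A$ is a fine lattice in $\mathbb T$, and only a small fraction of its points have a zero component. Put $x_0=0$.

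**Interpolation.** By (L3) and Fourier analysis on $\mathbb T[\varpi a]$, we have:

**(I1)** *For either choice of $a$, every $\mathbb T[\bar a]$-periodic function on $\pm x_*+\mathbb T[L]$ is the restriction of a combination of the $\chi_\nu$, $\nu\in\Lambda$.*

We also have:

**(I2)** *The value at $0$, together with the values, gradients and trace-free Hessians at $x_1,\dots,x_k$, are $5k+1$ independent functionals on $V$.*

To prove (I2), first consider these five jet functionals at all points $x\in\pm x_*+A$, acting on the $\bar A$-periodic characters $\chi_\nu$ with $\nu\in\Lambda$. A linear relation between them reads
$$\sum_xT_x(\arg\nu)\,\chi_\nu(x)=0,$$
where each $T_x$ is a trigonometric polynomial of degree at most two.

Within one class in (L3), with $a=\alpha_1\alpha_2$, the numbers $\chi_\nu(x)$ are fixed. The trigonometric polynomial $\sum_x\chi_\nu(x)T_x$ then has five zeros, so it vanishes. Varying the class gives $T_x=0$ for every $x$.

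So there is a real $\bar A$-periodic eigenfunction with prescribed jets at the $x_i$ and zero jets at the other points of $\pm x_*+A$. Its jets vanish on $\pm x_*+\bar A$ by periodicity, and its value at $0$ vanishes by (14). Summing it over $\Gamma$ gives an element of $V$ that has the prescribed jets and vanishes at $0$. Since $\varphi_0(0)\ne0$, (I2) follows.

**Selecting the peaks.** Let $U_*$ be the stabilizer of $x_*\in\mathbb T$ in $U$. It is $U$ for the square, and the group of cube roots of unity for the hexagon. Put $\eta=-\frac1{10}$ for the square and $\eta=\frac1{10}$ for the hexagon. Define two functions on $\mathbb T[L]$:

- $\theta(y)=0$ if the $A$-component of $y$ is zero, $\theta(y)=\eta$ if that component lies in $\bigcup_iU_*y_i$, and $\theta(y)=-1$ otherwise;
- $\theta'(y)=-1$ if the components of $y$ in $\mathbb T[\alpha_1]$ and $\mathbb T[\bar\alpha_2]$ are both nonzero, and $\theta'(y)=0$ otherwise.

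Let $\Theta(y)=\theta(y)+\theta(\bar y)+\theta'(y)+\theta'(\bar y)$. Then
$$\Theta(0)=0,\qquad\Theta=\eta\ \text{ on }\bigcup_i(U_*y_i\cup U_*\bar y_i),\qquad\Theta\le-\tfrac9{10}\ \text{ elsewhere}.$$
Applying (I1) to $\theta$ and $\theta'$, taking real parts and symmetrizing, we find $\psi\in V$ with $\psi(\pm(x_*+y))=\Theta(y)$.

For $y\in\mathbb T[L]$, (14) gives $\psi(y)=-\Theta(y)$ for the square and $\psi(y)=-\Theta(y)-\Theta(-y)$ for the hexagon. In the latter case, $\Theta(y)$ and $\Theta(-y)$ cannot both equal $\eta$. So in both cases $\psi$ has a strict minimum over $\mathbb T[L]$ at $0$.

Among the maximum points of $\varphi_0$ in $\overline\Pi$, the function $\psi$ is largest exactly on $\bigcup_i\Gamma x_i$. For the square this uses $x_*\notin\overline\Pi$.

For small $\varepsilon>0$, the local maxima of $\varphi_0+\varepsilon\psi$ near the $x_i$ have heights $\max\varphi_0+\varepsilon\eta+O(\varepsilon^2)$. By (I2) and the implicit function theorem, a correction of size $O(\varepsilon^2)$ in $V$ makes these heights equal. The competing extrema are separated from the selected ones by gaps of order $\varepsilon$. So the corrected function satisfies (A), with $x_0=0$ and with peaks within $O(\varepsilon)$ of the $x_i$.

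Condition (B) holds because symmetry gives $D^2\varphi(0)=-\frac\lambda2\varphi(0)I$ for all $\varphi\in V$. Condition (C′) follows from (I2), which is stable under small motions of the points.

Finally, $\Phi_\lambda(x_*)\le-\#\Lambda/2$, and $\chi_\nu(x_i)=\chi_\nu(x_*)$ whenever $L\mid\nu$. So (L1) gives
$$\left|\frac{\Phi_\lambda(x_i)}{\Phi_\lambda(x_*)}-1\right|\le\frac{16}{n+1}<\frac1{100k}.$$
Hence (D) holds for small $\varepsilon$, and Lemma 3 gives a $k$-configuration on $\Pi$.

### 7.2 Smoothing the corners

We must round the corners without splitting the eigenvalue. We use the transversality argument of Arnold and Colin de Verdière [1].

Deform $\Pi$ by a smooth $\Gamma$-equivariant vector field $Y$ that vanishes near the corners. By Hadamard's formula [6, §2.5], the first variation of $-\Delta$ on $V$ is the symmetric form
$$B_Y(\varphi,\psi)=\int_{\partial\Pi}B(\varphi,\psi)\,Y\cdot\mathbf n.$$
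Here $B(\varphi,\psi)=-\partial_{\mathbf n}\varphi\,\partial_{\mathbf n}\psi$ for Dirichlet conditions, and $B(\varphi,\psi)=\partial_s\varphi\,\partial_s\psi-\lambda\varphi\psi$ for Neumann conditions, with $s$ denoting arc length.

**Claim.** *Every symmetric form on $V$ equals $B_Y$ for some such $Y$.*

*Proof.* A basis of $V$ is given by $e_o=\sum_{\nu\in o}\chi_\nu$, where $o$ runs over the $\Gamma$-orbits in $\Lambda$. By duality, it suffices to show that the functions $B(e_o,e_{o'})$, for unordered pairs $\{o,o'\}$, are independent on one side of $\Pi$.

Take a side with direction $d=1-\mathrm i$ for the square, or $d=1$ for the hexagon. Then $\bar d/d\in U$. Let $p_o>0$ be the largest tangential frequency $\operatorname{Re}(\nu d)/|d|$ for $\nu\in o$. It is attained at exactly two elements, $\nu_o$ and $(\bar d/d)\bar\nu_o$. These are distinct because $n_3=1$.

The function $e_o$ is odd across the side in the Dirichlet case and even in the Neumann case. So the frequency $p_o$ occurs with nonzero coefficient in $\partial_{\mathbf n}e_o$, respectively in $e_o$. Thus $B(e_o,e_{o'})$ has highest frequency $p_o+p_{o'}$. In the Neumann case the additional factor in its coefficient is $-(p_op_{o'}+\lambda)\neq0$.

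We have $2|d|p_o=d\,(\nu_o+(\bar d/d)\bar\nu_o)$, and distinct orbits involve disjoint pairs of monomials. By (L2), the sums $p_o+p_{o'}$ are distinct for distinct unordered pairs. This proves independence. ∎

Choose fields $Y_l$ such that the $B_{Y_l}$ form a basis of the symmetric forms. Let $\Pi_\delta$ be obtained by rounding the corners smoothly and $\Gamma$-invariantly, using a fixed convex arc scaled by $\delta$, with $\Pi_0=\Pi$. Put
$$\Omega_{\delta,t}=\Bigl(\mathrm{id}+\sum_l t_lY_l\Bigr)\Pi_\delta.$$
For small $(\delta,t)$, these domains are uniformly Lipschitz and vary continuously. Their Dirichlet or Neumann resolvents, extended by zero to $L^2(\mathbb R^2)$, are therefore norm continuous in $(\delta,t)$ [6, §2.3].

Let $V_{\delta,t}$ be the sum of the $\Gamma$-invariant eigenspaces with eigenvalues near $\lambda$. Let $I_{\delta,t}:V\to V_{\delta,t}$ be the isometric factor in the polar decomposition of the orthogonal projection. Then
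$$\mathcal B(\delta,t)=I_{\delta,t}^*(-\Delta-\lambda)I_{\delta,t}$$
is a continuous family of symmetric operators on $V$, and
$$\mathcal B(0,t)=\sum_l t_lB_{Y_l}+o(|t|).$$
Hadamard's formula gives this expansion with an isometry obtained by pulling back to $\Pi$. Our isometry differs from that one by an orthogonal map tending to the identity, which only affects the $o(|t|)$ term.

By Brouwer's theorem, there is a sequence $(\delta,t)\to0$ with $\delta>0$ and $\mathcal B(\delta,t)=0$. Along it, $\Omega_{\delta,t}$ is smooth and simply connected, and $V_{\delta,t}$ is its full $\Gamma$-invariant eigenspace for $\lambda$.

For $\varphi\in V$, interior estimates give $I_{\delta,t}\varphi\to\varphi$ in $C^\infty_{\rm loc}(\Pi)$. The De Giorgi–Nash–Moser Hölder estimates hold uniformly up to the boundary. So, regarding $\varphi$ as a function on the whole plane, we also have $\sup_{\Omega_{\delta,t}}|I_{\delta,t}\varphi-\varphi|\to0$.

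Hence the functions $M_j,a_j$ for the new domains converge in $C^1$ near $\varphi_*$, and no new global extrema appear. By (C) and the implicit function theorem, $M_1=\dots=M_k$ at some point tending to $\varphi_*$. There, conditions (A), (C), (D) persist, and (B) holds by symmetry.

We obtain a $k$-configuration on a smooth simply connected planar domain, for either boundary condition. Together with Theorem 2 and Sections 6 and 7.1, this proves Theorem 1. ∎
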